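\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\secref}[1]{Sect.~\ref{#1}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BF}{\mathbb F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\sg}{\mathsf g}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

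\title{The sharp Hardy embedding on the Wallach set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weighted Dirichlet spaces of the unit ball in $\BC^d$ embed contractively into the
critical Hardy spaces, in every dimension and for every real exponent. The same holds at all non-zero Wallach
parameters below the Hardy parameter, on every irreducible bounded symmetric domain that is not a tube with
root multiplicity $a>2$. We find the extremals and prove quadratic stability. As a consequence, Gaussians
maximize the Fourier extension inequality for the cone of positive semi-definite real or complex matrices of
any given size and rank.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{The problem}

\sssec{}

For $\lambda>0$, let $\CH_\lambda$ be the Hilbert space of holomorphic functions on the unit ball of $\BC^d$
with reproducing kernel $(1-\langle z,w\rangle)^{-\lambda}$. In terms of Taylor coefficients,
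$$\Big\|\sum_\alpha f_\alpha z^\alpha\Big\|^2_\lambda=
\sum_\alpha \frac{\alpha!\,|f_\alpha|^2}{\lambda(\lambda+1)\cdots(\lambda+|\alpha|-1)}.$$
For $\lambda=d$ this is the Hardy space $H^2$. For $\lambda<d$ one obtains the weighted Dirichlet spaces,
among them the Drury--Arveson space $\CH_1$.

\medskip

A function in $\CH_\lambda$ with $\lambda<d$ has boundary values in $L^{2d/\lambda}$ of the unit sphere $S$,
see \cite{BB}. The question is whether this embedding is a \emph{contraction}, that is, whether
\begin{equation} \label{e:ball}
\Big(\int_S |f|^{2d/\lambda}\,d\sigma\Big)^{\lambda/2d}\leq \|f\|_\lambda,
\end{equation}
where $\sigma$ is the invariant probability measure. Reproducing kernels give equality.

\sssec{}

When $p=d/\lambda$ is an integer, \eqref{e:ball} has an algebraic explanation. Multiplication of functions
is a contraction $\CH_\lambda\otimes \CH_\mu\to \CH_{\lambda+\mu}$, so that
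$\|f^p\|_{d}\leq \|f\|^p_\lambda$. Inequalities of this kind go back to Carleman, and were developed by
Burbea \cite{Bu}. For other values of $p$ the function $f^p$ need not exist.

\medskip

We prove \eqref{e:ball} for all $d$ and all $0<\lambda<d$, and we show that equality holds only for multiples of
reproducing kernels.

\sssec{}

The question makes sense on any irreducible bounded symmetric domain. The sphere is replaced by the Shilov
boundary, $d$ is replaced by $\nu=\dim/\operatorname{rank}$, and $\lambda$ runs through the \emph{Wallach set},
which consists of a half-line and finitely many further points. Theorem~\ref{t:main} gives the answer for all
Wallach parameters $0<\lambda<\nu$ on the following domains: rectangular matrices of any size, symmetric matrices,
skew-symmetric matrices of odd size, and the exceptional domain of dimension $16$.

\sssec{}

At the discrete Wallach points of a tube domain, the inequality becomes a Fourier extension estimate.
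Let $\BF$ be $\BR$ or $\BC$, and let $1\leq k<n$. For a function $F$ on $n\times k$ matrices over $\BF$ and a
self-adjoint $n\times n$ matrix $x$, set
$$\CE F(x)=\int F(y)\,e^{i\tr(xyy^*)}\,dy.$$
This is the extension operator of the cone of positive semi-definite matrices of rank $k$.
Theorem~\ref{t:extension} computes its norm from $L^2$ to $L^q$, where
$$q=\frac{2(n+1)}{k}\ \text{ for } \BF=\BR, \qquad q=\frac{2n}{k}\ \text{ for } \BF=\BC,$$
and says that the maximizers are exactly the Gaussians $c\,e^{-\tr(Ayy^*)}$. Every rational number $q>2$ occurs
in this way.

\ssec{Relation to earlier work}

\sssec{}

For $d=1$, the inequality \eqref{e:ball} was conjectured for all exponents by Brevig, Ortega-Cerd\`a, Seip and Zhao
\cite{BOSZ}. It was proved by Llinares \cite{Ll}, who built on Kulikov's solution \cite{Ku} of the Lieb--Solovej
conjecture \cite{LS} for Bergman spaces of the disc. To our knowledge, for $d\geq 2$ the inequality \eqref{e:ball}
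was not known for any non-integer $p$.

\sssec{}

The recent results in several variables concern the Bergman range, in which the norm of $\CH_\lambda$ is an integral
of $|f|^2$. Kalaj's preprint \cite{Ka} derives the Lieb--Solovej inequality on the ball from an isoperimetric theorem.
Van Haastrecht and Zhang \cite{vHZ} treat holomorphic discrete series of any rank, for even integer exponents.
Our parameters lie on the other side of the Hardy space, where the norm is no longer such an integral.

\sssec{}

For $n=2$ and $k=1$, our cones are the light cones in $\BR^{1+2}$ and $\BR^{1+3}$, with $q=6$ and $q=4$. In these two
cases Theorem~\ref{t:extension} is due to Foschi \cite{Fo}. His argument, like most proofs of sharp extension
inequalities (see the survey \cite{FO}), needs $q$ to be an even integer. The new cases of
Theorem~\ref{t:extension} are those in which $q$ is not an even integer. An example is the $L^2\to L^3$ inequality
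for Hermitian $3\times 3$ matrices of rank $2$.

\ssec{How does the proof work?}

\sssec{}

The general scheme is that of Frank and Lieb \cite{FL}, which has its origins in the work of Hersch \cite{He} and
Chang--Yang \cite{CY}. One moves a maximizer $f$ by an automorphism so that the measure $|f|^q\sigma$ has barycenter
$0$. One then sums the second variation over the directions $z_jf$, where the $z_j$ are the coordinates.

\medskip

In higher rank these directions cannot be used on the whole Wallach set. At the discrete points $z_jf$ does not
even belong to $\CH_\lambda$, and near the end of the half-line its norm blows up.

\sssec{}

We replace multiplication by $z_j$ by an operator $A_j$, obtained by conjugating it with the operator
that compares the norms of $\CH_\lambda$ and $H^2$. The operator $A_j$ is non-local, and we cannot evaluate the second
variation in the direction $A_jf$. We can, however, estimate it by a term that is \emph{linear} in $A_jf$, and this term
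involves only $\sum_j \ol z_jA_jf$. On the Shilov boundary this sum is again the boundary value of an element of
$\CH_\lambda$, so the term is computed by the first variation.

\medskip

What remains is an inequality for the coefficients of a Pieri rule. A second family of operators, which lower the degree,
makes the resulting estimate strict, uniformly in the degree. This lets us work with maximizing sequences, and we need no
concentration-compactness argument.

\ssec{What is not proved?}

We do not treat the tube domains with $a>2$. These are the skew-symmetric matrices of even size $\geq 4$, the Lie balls of
dimension $\geq 5$, and the exceptional domain of dimension $27$. The Pieri inequality is false for them, see
Remark~\ref{r:failure}. In particular, we make no claim about light cones in space dimension $\geq 4$.

\ssec{Conventions}

Inner products are linear in the first variable. We write $\|\cdot\|_{L^q}$ for Lebesgue norms and
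$\|\cdot\|_\lambda$ for the norm of $\CH_\lambda$. Complex powers of a non-vanishing holomorphic function are
defined by means of a holomorphic logarithm, chosen to be real at the base point if the function is positive there.

\section{The spaces and the main theorem}

The facts recalled in Sects.~\ref{ss:domains}--\ref{ss:spaces} can be found in \cite{FK1}, \cite{FK2} and \cite{Ko},
unless another source is given. For the ball they are elementary.

\ssec{Recollections on bounded symmetric domains} \label{ss:domains}

\sssec{}

Let $D\subset \BC^d$ be an irreducible bounded symmetric domain in its circled convex realization.
Let $G$ be the identity component of its automorphism group, and let $K$ be the stabilizer of $0$. The group $K$ is
linear and contains the scalar rotations.

\medskip

Let $r$ be the rank and let $a,b$ be the root multiplicities. For $r=1$ we put $a=2$ and $b=d-1$. The domain is of
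\emph{tube type} if $b=0$. Set
$$\theta=\frac a2,\qquad \nu=\frac dr=1+b+(r-1)\theta,\qquad \sg=2+b+(r-1)a.$$

The Shilov boundary $S$ is a single $K$-orbit, and $\sigma$ denotes its invariant probability measure. We use
coordinates $z_1,\dots,z_d$ that are orthonormal for the $K$-invariant inner product normalized by
\begin{equation} \label{e:radius}
\sum_j |z_j|^2=r,\qquad z\in S.
\end{equation}

\sssec{}

Let $h(z,w)$ be the generic norm of $D$. It is a $K$-invariant polynomial in $z$ and $\ol w$ of the form
$$h(z,w)=1-\langle z,w\rangle+(\text{terms of bidegree } (j,j),\ 2\leq j\leq r),$$
and it has no zeros on $\ol D\times D$. The function $h(w,w)$ is positive on $D$ and vanishes on $\partial D$.
For rectangular and for symmetric matrices, $h(z,w)=\det(1-zw^*)$.

\medskip

Let $z\in \ol D$ and $w\in D$. The polynomial $t\mapsto h(tz,w)$ has no zeros with $|t|\leq 1$, so it equals
$\prod_{i=1}^r(1-t\zeta_i)$ with $|\zeta_i|<1$. Therefore
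\begin{equation} \label{e:h bounds}
|h(z,w)|\leq 2^r,\qquad |\Im\log h(z,w)|\leq \frac{\pi r}{2},\qquad
\int_0^{2\pi}\log|h(e^{it}z,w)|\,dt=0.
\end{equation}

\sssec{}

Every $\gamma\in G$ extends biholomorphically to a neighborhood of $\ol D$ and preserves $S$. Put
$j_\gamma=(\det \gamma')^{1/\sg}$. Then
\begin{equation} \label{e:cocycle}
h(\gamma z,\gamma w)=j_\gamma(z)\,h(z,w)\,\ol{j_\gamma(w)},\qquad
d\sigma(\gamma z)=|j_\gamma(z)|^{2\nu}\,d\sigma(z).
\end{equation}

\ssec{Recollections on polynomials}

\sssec{}

The space of holomorphic polynomials is a direct sum $\bigoplus_\bm \CP_\bm$ of irreducible and pairwise non-isomorphic
$K$-modules, indexed by the partitions $\bm=(m_1\geq\dots\geq m_r\geq 0)$. Elements of $\CP_\bm$ are homogeneous of degree
$|\bm|=\sum m_k$. We identify polynomials with their restrictions to $S$, and we let $P_\bm$ be the orthogonal projection
of $L^2(S)$ onto $\CP_\bm$.

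\medskip

Let $\eps_1,\dots,\eps_r$ be the standard basis of $\mathbb Z^r$, and set
$$c_k=c_k(\bm)=m_k-(k-1)\theta,\qquad (s)_\bm=\prod_{k=1}^r\prod_{i=0}^{m_k-1}\big(s-(k-1)\theta+i\big).$$
Thus
\begin{equation} \label{e:add box}
(s)_{\bm+\eps_k}=(s)_\bm\cdot (s+c_k),\qquad \nu+c_k\geq 1.
\end{equation}

\sssec{}

Let $\|\cdot\|_F$ be the Fischer norm, for which $\|1\|_F=1$ and $\partial_j$ is adjoint to multiplication by $z_j$.
Let $K_\bm$ be the reproducing kernel of $\CP_\bm$ for this norm. The formulas of Faraut and Kor\'anyi \cite{FK1} are
\begin{equation} \label{e:FK}
h(z,w)^{-s}=\sum_\bm (s)_\bm K_\bm(z,w),\qquad
\|f\|^2_{L^2(S)}=\frac{\|f\|_F^2}{(\nu)_\bm}\quad (f\in \CP_\bm).
\end{equation}
The series converges locally uniformly on $D\times D$ for every $s\in \BC$.

\sssec{} \label{sss:Pieri}

Let $e\in S$ and let $L\subset K$ be its stabilizer. The space of $L$-invariants in $\CP_\bm$ is one-dimensional. It is
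spanned by the spherical polynomial $\phi_\bm$, normalized by $\phi_\bm(e)=1$. The Pieri rule reads
\begin{equation} \label{e:Pieri}
\langle z,e\rangle\,\phi_\bm(z)=\sum_{k=1}^r w_k(\bm)\,\phi_{\bm+\eps_k}(z),\qquad
w_k(\bm)=\prod_{l\neq k}\frac{c_k-c_l+\theta}{c_k-c_l}.
\end{equation}
The coefficient $w_k(\bm)$ vanishes if $\bm+\eps_k$ is not a partition, and such terms are omitted throughout.

\medskip

For tube domains, \eqref{e:Pieri} is in \cite{Zh}; it is the Pieri rule for Jack polynomials with parameter $2/a$
\cite[Ch.~VI]{Ma}, normalized to take the value $1$ at $(1,\dots,1)$. The general case is the same identity, because
$\phi_\bm$ is the pullback of the spherical polynomial of the maximal tube subdomain through $e$ under the orthogonal
projection \cite[Sect.~2]{FK1}. For the ball, $\phi_m=\langle z,e\rangle^m$ and $w_1=1$.

\ssec{The Wallach set} \label{ss:spaces}

\sssec{}

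The Wallach set consists of those $\lambda\in \BR$ for which all $(\lambda)_\bm$ are non-negative. It equals
$$\{0,\theta,\dots,(r-1)\theta\}\cup \big((r-1)\theta,\infty\big).$$
For such $\lambda$, let $\CH_\lambda$ be the Hilbert space of holomorphic functions on $D$ with reproducing kernel
$h(z,w)^{-\lambda}$. Call $\bm$ \emph{admissible} if $(\lambda)_\bm>0$. By \eqref{e:FK}, $\CH_\lambda$ is the orthogonal
sum of the $\CP_\bm$ with $\bm$ admissible, and
\begin{equation} \label{e:norms}
\|f\|_\lambda^2=\frac{\|f\|_F^2}{(\lambda)_\bm}=\frac{(\nu)_\bm}{(\lambda)_\bm}\,\|f\|^2_{L^2(S)},\qquad f\in \CP_\bm.
\end{equation}
In particular, $\CH_\nu$ is the Hardy space.

\sssec{}

Let $\CM\subset \CH_\lambda$ be the set of functions $c\,h(\cdot,w)^{-\lambda}$ with $c\in \BC$ and $w\in D$.
By \eqref{e:cocycle}, for $\gamma\in G$ the operator
$$U_\gamma f=j_\gamma^\lambda\cdot (f\circ \gamma)$$
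is unitary on $\CH_\lambda$ and preserves $\CM$. The choice of branch changes it only by a scalar of modulus one.

\ssec{The main theorem}

\sssec{}

For the rest of the paper, $\lambda$ is a point of the Wallach set with $0<\lambda<\nu$, and
$$p=\frac{\nu}{\lambda}>1,\qquad q=2p.$$
We impose the condition
\begin{equation} \label{e:hypothesis}
1+b\geq \theta.
\end{equation}
It holds for rectangular matrices, including the ball ($a=2$), for symmetric matrices ($a=1$), for skew-symmetric
matrices of odd size ($a=4$, $b=2$), and for the $16$-dimensional exceptional domain ($a=6$, $b=4$). Thus it excludes
only the tube domains with $a>2$.

\begin{thm} \label{t:main}
Assume \eqref{e:hypothesis}, and let $f\in \CH_\lambda$.

\smallskip

\noindent{\em(a)} The function $f$ has boundary values in $L^q(S)$, and $\|f\|_{L^q(S)}\leq \|f\|_\lambda$.

\smallskip

\noindent{\em(b)} Equality holds if and only if $f\in \CM$.

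\smallskip

\noindent{\em(c)} There is a constant $c>0$, depending only on $D$ and $\lambda$, such that
$$\|f\|_\lambda^2-\|f\|_{L^q(S)}^2\geq c\cdot \dist(f,\CM)^2,$$
where the distance is taken in $\CH_\lambda$.
\end{thm}

\section{Reduction to centered sequences}

In this section we deduce Theorem~\ref{t:main} from a statement about maximizing sequences,
Proposition~\ref{p:key}.

\ssec{The inequality with some constant}

\begin{prop} \label{p:bounded}
There is a constant $C_0$ such that $\|f\|_{L^q(S)}\leq C_0\|f\|_\lambda$ for all polynomials $f\in \CH_\lambda$.
\end{prop}

\begin{proof}

We use analytic interpolation, as in \cite{Str}. Fix $0<t<1$. For $s\in \BC$, let $T_s$ be the integral operator on $S$
with kernel $h(tx,ty)^{-s}$. By \eqref{e:FK},
$$T_s=\sum_\bm t^{2|\bm|}\,\frac{(s)_\bm}{(\nu)_\bm}\,P_\bm.$$
The kernel is entire in $s$. By \eqref{e:h bounds} it is $O(e^{\pi r|\Im s|/2})$ on the strip $0\leq \Re s\leq \nu$, and
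$$\|T_{i\tau}\|_{L^1\to L^\infty}\leq e^{\pi r|\tau|/2},\qquad \tau\in \BR.$$
Since $\nu-(k-1)\theta\geq 1$ for all $k$, we have
$$\frac{|(\nu+i\tau)_\bm|}{(\nu)_\bm}\leq \prod_{l\geq 1}\Big(1+\frac{\tau^2}{l^2}\Big)^{r/2}\leq e^{\pi r|\tau|/2},$$
and hence $\|T_{\nu+i\tau}\|_{L^2\to L^2}\leq e^{\pi r|\tau|/2}$. Stein's interpolation theorem \cite{St} gives
$\|T_\lambda\|_{L^{q'}\to L^q}\leq C_0^2$, where $q'$ is the conjugate exponent and $C_0$ does not depend on $t$.
Letting $t\to 1$ in $\langle T_\lambda g,g\rangle$, we get
$$\sum_\bm \frac{(\lambda)_\bm}{(\nu)_\bm}\,\|P_\bm g\|^2_{L^2}\leq C_0^2\,\|g\|^2_{L^{q'}},\qquad g\in L^2(S).$$
By \eqref{e:norms} and the Cauchy--Schwarz inequality, it follows that
$|\int f\ol g\,d\sigma|\leq C_0\|f\|_\lambda\|g\|_{L^{q'}}$.

\end{proof}

\sssec{} \label{sss:boundary}

Restriction to $S$ therefore extends to a bounded map $\CH_\lambda\to L^q(S)$. We denote the image of $f$ again by $f$.
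As $t\to 1$, the dilates $f(t\,\cdot)$ converge to $f$ in $\CH_\lambda$, so this image is their limit in $L^q(S)$.

\medskip

Since $q\lambda=2\nu$, formula \eqref{e:cocycle} shows that
\begin{equation} \label{e:pushforward}
|U_\gamma f|^q\,\sigma=(\gamma^{-1})_*\big(|f|^q\,\sigma\big).
\end{equation}
This is immediate for polynomials, and it extends to $\CH_\lambda$ by continuity. So $U_\gamma$ preserves both norms in
Theorem~\ref{t:main}. Every element of $\CM$ is a multiple of some $U_\gamma 1$, and hence the two norms agree on $\CM$.

\ssec{Centering}

\sssec{}

We call $f\in \CH_\lambda$ \emph{centered} if
$$\int_S z_j\,|f|^q\,d\sigma=0,\qquad j=1,\dots,d.$$

\begin{lem} \label{l:center}
For every non-zero polynomial $f\in \CH_\lambda$ there is $\gamma\in G$ such that $U_\gamma f$ is centered.
\end{lem}

\begin{proof}

Consider the following smooth function on $D$:
$$\beta_f(w)=\int_S \log\frac{|h(z,w)|^2}{h(w,w)}\,|f(z)|^q\,d\sigma(z).$$
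By \eqref{e:h bounds}, the function $\log|h(\cdot,w)|$ has mean zero on $S$ and is at most $r\log 2$. Its $L^1$ norm
is therefore at most $2r\log 2$. As $f$ is bounded on $S$, we obtain
$$\beta_f(w)=-\|f\|_{L^q}^q\cdot \log h(w,w)+O(1).$$
Thus $\beta_f$ tends to $+\infty$ at $\partial D$, and it attains its minimum at some $w_0\in D$.

\medskip

Choose $\gamma$ with $\gamma(0)=w_0$. By \eqref{e:cocycle} and \eqref{e:pushforward}, the function
$\beta_{U_\gamma f}$ differs from $\beta_f\circ \gamma$ by a constant, so it has a minimum at $0$. Its differential at $0$ is
$$w\mapsto -2\Re\int_S \langle z,w\rangle\,|U_\gamma f|^q\,d\sigma,$$
and this must vanish.

\end{proof}

\ssec{Maximizing sequences}

\sssec{}

Set
$$C=\sup\{\|f\|^q_{L^q}\ :\ \|f\|_\lambda=1\}.$$
This number is finite by Proposition~\ref{p:bounded}, and $C\geq 1$. A \emph{maximizing sequence} is a sequence of unit
vectors $f_n\in \CH_\lambda$ with $\|f_n\|_{L^q}^q\to C$. The following statement is proved in \secref{s:variation}.

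\begin{prop} \label{p:key}
Assume \eqref{e:hypothesis}. If $(f_n)$ is a maximizing sequence of centered functions, then
$\|f_n-f_n(0)\|_\lambda\to 0$.
\end{prop}

\sssec{Proof of Theorem~\ref{t:main}(a)}

Let $(f_n)$ be any maximizing sequence. Choose polynomials $g_n\in \CH_\lambda$ of norm one with
$\|f_n-g_n\|_\lambda\to 0$, and choose $\gamma_n$ so that $U_{\gamma_n}g_n$ is centered. The functions $U_{\gamma_n}g_n$
form a maximizing sequence. By Proposition~\ref{p:key}, their distance from the constants of modulus one tends to zero
in $\CH_\lambda$, and hence also in $L^q(S)$. Therefore $C=1$. \qed

\medskip

Since the operators $U_\gamma$ preserve $\CM$, the same argument shows that
\begin{equation} \label{e:compactness}
\dist(f_n,\CM)\to 0 \quad\text{for every maximizing sequence } (f_n).
\end{equation}

\sssec{Proof of Theorem~\ref{t:main}(b)}

Let $k_w=h(w,w)^{\lambda/2}\,h(\cdot,w)^{-\lambda}$ be the normalized reproducing kernel. Then
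$$\dist(f,\CM)^2=\|f\|_\lambda^2-\sup_{w\in D}|\langle f,k_w\rangle_\lambda|^2,\qquad
|\langle f,k_w\rangle_\lambda|^2=|f(w)|^2\,h(w,w)^\lambda.$$
The last expression tends to zero at $\partial D$ if $f$ is a polynomial, and hence, by density, for every
$f\in \CH_\lambda$. So the distance from $f$ to $\CM$ is always attained.

\medskip

If a unit vector $f$ gives equality, we apply \eqref{e:compactness} to the constant sequence and conclude that $f\in \CM$.
The converse was noted in \secref{sss:boundary}. \qed

\sssec{Proof of Theorem~\ref{t:main}(c)}

We follow the scheme of Bianchi and Egnell \cite{BE}. If (c) fails, there are unit vectors $f_n$ with
$$\delta_n:=\dist(f_n,\CM)>0,\qquad 1-\|f_n\|_{L^q}^2=o(\delta_n^2).$$
As $\delta_n\leq 1$, they form a maximizing sequence, and $\delta_n\to 0$ by \eqref{e:compactness}.

\medskip

After applying some $U_\gamma$ and a phase, we may assume that $|f_n(w)|^2h(w,w)^\lambda$ is maximal at $w=0$, and that
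$t_n:=f_n(0)>0$. Then $f_n=t_n+\varphi_n$ with $\|\varphi_n\|_\lambda=\delta_n$ and $t_n^2=1-\delta_n^2$. The function
$\varphi_n$ has no constant term. It also has no linear term, because $0$ is a critical point.

\medskip

By rotation invariance, $\varphi_n$ and $\varphi_n^2$ have mean zero on $S$. Taylor's formula (see \secref{sss:smooth})
gives
$$\|f_n\|^q_{L^q}=t_n^q+p^2\,t_n^{q-2}\,\|\varphi_n\|^2_{L^2}+o(\delta_n^2),$$
and hence
$$\|f_n\|^2_{L^q}=t_n^2+p\,\|\varphi_n\|_{L^2}^2+o(\delta_n^2).$$

For admissible $\bm$, the ratio $(\lambda)_\bm/(\nu)_\bm$ is a product of $|\bm|$ factors of the form
$(\lambda+x)/(\nu+x)$, all of which lie in $(0,1)$. If $|\bm|\geq 2$, one factor has $x=0$, and another has $x=1$ or
$x=-\theta$. By \eqref{e:norms}, it follows that
$$p\,\|\varphi_n\|_{L^2}^2\leq \frac{\lambda+1}{\nu+1}\,\delta_n^2.$$
Therefore $1-\|f_n\|_{L^q}^2\geq \frac{\nu-\lambda}{\nu+1}\,\delta_n^2+o(\delta_n^2)$, which is a contradiction. \qed

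\section{Raising and lowering operators} \label{s:operators}

Here we construct the directions in which the second variation will be tested.

\ssec{An identity on the Shilov boundary}

\begin{lem} \label{l:contraction}
Let $f\in \CP_\bm$ and let $\bn$ be a partition. Put $w=w_k(\bm)$ if $\bn=\bm+\eps_k$, and $w=0$ if $\bn$ is not of
this form. Then
$$\sum_j \ol z_j\,P_\bn(z_jf)=w\cdot f\ \text{ on } S,\qquad
\sum_j\|P_\bn(z_jf)\|^2_{L^2}=w\cdot \|f\|_{L^2}^2.$$
\end{lem}

\begin{proof}

Fix $e\in S$, with stabilizer $L$. The value at $e$ of the first sum is
$$P_\bn\big(\langle\cdot,e\rangle f\big)(e).$$
This is an $L$-invariant linear functional of $f\in \CP_\bm$. By \secref{sss:Pieri} such functionals form a
one-dimensional space, so it is a multiple of $f\mapsto f(e)$. Taking $f=\phi_\bm$ and using \eqref{e:Pieri}, we see
that the multiple is $w$. This proves the first identity, since $e$ was arbitrary. To get the second, multiply by $\ol f$
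and integrate.

\end{proof}

It follows that $w_k(\bm)\geq 0$ and that $z_j\CP_\bm\subset \bigoplus_k\CP_{\bm+\eps_k}$. Passing to Fischer adjoints,
we also get $\partial_j\CP_\bm\subset \bigoplus_k\CP_{\bm-\eps_k}$.

\ssec{The Pieri inequality}

\sssec{}

For a partition $\bm$, set
$$\kappa(\bm)=\sum_{k=1}^r w_k(\bm)\,\frac{\lambda+c_k}{\nu+c_k}.$$
The next lemma is the only place where \eqref{e:hypothesis} is used.

\begin{lem} \label{l:kappa}
Assume \eqref{e:hypothesis}. Then $r/p\leq \kappa(\bm)\leq r$ for every $\bm$.
\end{lem}

\begin{proof}

The numbers $c_1,\dots,c_r$ are distinct, and comparison of residues gives
$$\prod_{l=1}^r\Big(1+\frac{\theta}{x-c_l}\Big)=1+\theta\sum_{k=1}^r\frac{w_k(\bm)}{x-c_k}.$$
Expanding at $x=\infty$, we find that $\sum_k w_k(\bm)=r$. This yields the upper bound, and also the formula
\begin{equation} \label{e:kappa}
\kappa(\bm)=r-(\nu-\lambda)\sum_k\frac{w_k(\bm)}{\nu+c_k}.
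\end{equation}
Evaluating at $x=-\nu$, we find that
\begin{equation} \label{e:product}
1-\theta\sum_k\frac{w_k(\bm)}{\nu+c_k}=\prod_{l=1}^r\Big(1-\frac{\theta}{\nu-(l-1)\theta+m_l}\Big).
\end{equation}
We have $\nu-(l-1)\theta\geq 1+b\geq \theta$. So the $l$-th factor is non-negative, and it increases with $m_l$.
The product is therefore smallest at $\bm=0$, where it telescopes to $1-r\theta/\nu$. Thus
$\sum_k w_k(\bm)/(\nu+c_k)\leq r/\nu$, and \eqref{e:kappa} gives $\kappa(\bm)\geq r\lambda/\nu$.

\end{proof}

\begin{rem} \label{r:failure}
For a tube domain with $a>2$ and for $m_r=0$, the last factor in \eqref{e:product} is negative and the others are
positive. The lower bound then fails already for $\bm=(1,0,\dots,0)$.
\end{rem}

\ssec{Definition of the operators}

\sssec{}

For admissible $\bm$ and $f\in \CP_\bm$, define
$$A_jf=\sum_k\frac{\lambda+c_k}{\nu+c_k}\,P_{\bm+\eps_k}(z_jf),\qquad
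B_jf=\frac{\partial_jf}{|\bm|},\qquad \kappa f=\kappa(\bm)f,$$
with $B_jf=0$ if $\bm=0$.

\medskip

These polynomials belong to $\CH_\lambda$, by \eqref{e:add box}. Indeed, if the partition $\bm+\eps_k$ is not admissible,
then $\lambda+c_k=0$. Also, every partition of the form $\bm-\eps_k$ is admissible.

\begin{prop} \label{p:operators}
The operators $A_j$, $B_j$ and $\kappa$ extend to bounded operators on $\CH_\lambda$. For every $f\in \CH_\lambda$:

\smallskip

\noindent{\em(a)} $\sum_j\ol z_j\,A_jf=\kappa f$ on $S$, and
$\sum_j\|A_jf\|_\lambda^2=\langle \kappa f,f\rangle_\lambda$;

\smallskip

\noindent{\em(b)} $\sum_j z_j\,B_jf=f-f(0)$ on $S$, and
$\sum_j\|B_jf\|^2_\lambda\leq (\lambda+1)\,\|f-f(0)\|_\lambda^2$.
\end{prop}

\begin{proof}

It is enough to prove (a) and (b) for polynomials. Boundedness then follows from $0\leq \kappa(\bm)\leq r$, and the
identities on $S$ pass to the limit by Proposition~\ref{p:bounded}.

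\medskip

The Hermitian forms $\sum_j\langle A_jf,A_jf'\rangle_\lambda$ and $\sum_j\langle B_jf,B_jf'\rangle_\lambda$ are
$K$-invariant. By Schur's lemma, distinct $\CP_\bm$ are orthogonal for both. So we may take $f\in \CP_\bm$.

\medskip

The first identity in (a) follows from Lemma~\ref{l:contraction}. For the second, we use \eqref{e:norms},
\eqref{e:add box} and the same lemma. Summing over those $k$ for which $\bm+\eps_k$ is admissible, we get
$$\sum_j\|A_jf\|^2_\lambda
=\sum_k\Big(\frac{\lambda+c_k}{\nu+c_k}\Big)^2\cdot \frac{(\nu)_\bm\,(\nu+c_k)}{(\lambda)_\bm\,(\lambda+c_k)}
\cdot w_k(\bm)\,\|f\|^2_{L^2}=\kappa(\bm)\,\|f\|_\lambda^2.$$

The identity in (b) is Euler's. For the inequality, let $N=|\bm|\geq 1$. We have
$$\frac{(\lambda)_\bm}{(\lambda)_{\bm-\eps_k}}=\lambda+c_k-1\leq \lambda+N,\qquad
\sum_j\|\partial_jf\|_F^2=N\,\|f\|_F^2.$$
By \eqref{e:norms}, it follows that $\sum_j\|B_jf\|_\lambda^2\leq \frac{\lambda+N}{N}\,\|f\|_\lambda^2$.

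\end{proof}

\section{The second variation} \label{s:variation}

This section contains the proof of Proposition~\ref{p:key}. We fix a maximizing sequence $(f_n)$ of centered functions.

\ssec{Approximate conditions for a maximum}

\sssec{} \label{sss:smooth}

Regard $\CH_\lambda$ as a real Hilbert space, and consider the non-negative function
$$E(f)=C\,\|f\|_\lambda^q-\int_S|f|^q\,d\sigma.$$
Since $q>2$, the function $u\mapsto |u|^q$ on a real Hilbert space is of class $C^2$, and its Hessian $H$ satisfies
$$\|H(u+v)-H(u)\|\leq \operatorname{const}\cdot(|u|+|v|)^{q-2-\eta}\,|v|^\eta,\qquad \eta=\min(1,q-2).$$
We apply this to $\CH_\lambda$ and to $\BC$. By H\"older's inequality and Proposition~\ref{p:bounded}, both terms of $E$
are of class $C^2$, with Hessians that are bounded and $\eta$-H\"older on bounded sets.

\sssec{}

Let $\mu_n=C^{-1}|f_n|^q\,\sigma$. This measure has mass at most $1$. For $\varphi\in \CH_\lambda$, the quotient
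$\varphi/f_n$ is defined $\mu_n$-almost everywhere and lies in $L^q(\mu_n)$. Introduce the positive definite real quadratic
form
$$Q(u)=|u|^2+(q-2)(\Re u)^2=p\,|u|^2+(p-1)\Re(u^2),\qquad u\in \BC.$$

\begin{lem} \label{l:variation}
Let $(\varphi_n)$ be a bounded sequence in $\CH_\lambda$.

\smallskip

\noindent{\em(a)} $\Re\int (\varphi_n/f_n)\,d\mu_n=\Re\langle \varphi_n,f_n\rangle_\lambda+o(1)$.

\smallskip

\noindent{\em(b)} If $\langle\varphi_n,f_n\rangle_\lambda=0$ for all $n$, then
$\int Q(\varphi_n/f_n)\,d\mu_n\leq \|\varphi_n\|^2_\lambda+o(1)$.
\end{lem}

\begin{proof}

Let $x_n$ and $y_n$ be the first and second derivatives of $t\mapsto E(f_n+t\varphi_n)$ at $0$. By
\secref{sss:smooth}, the $y_n$ are bounded, and there is a constant $M$ such that
$$0\leq E(f_n\pm t\varphi_n)\leq E(f_n)\pm t\,x_n+\tfrac12\, t^2y_n+M\,t^{2+\eta},\qquad 0<t\leq 1.$$
Recall that $E(f_n)\to 0$. Choose the sign opposite to that of $x_n$, divide by $t$, and let first $n\to\infty$ and then
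$t\to 0$. This gives $x_n\to 0$. Adding the two inequalities and dividing by $t^2$, we get in the same way
$\liminf y_n\geq 0$.

\medskip

It remains to compute the derivatives. We have
$$x_n=qC\Big(\Re\langle\varphi_n,f_n\rangle_\lambda-\Re\int\frac{\varphi_n}{f_n}\,d\mu_n\Big),$$
and, under the hypothesis of (b),
$$y_n=qC\Big(\|\varphi_n\|_\lambda^2-\int Q\Big(\frac{\varphi_n}{f_n}\Big)\,d\mu_n\Big).$$

\end{proof}

\sssec{}

We now replace the quadratic term in Lemma~\ref{l:variation}(b) by a linear one. The centering allows us to drop the
orthogonality assumption at the same time.

\begin{lem} \label{l:linear}
Let $\ell$ be a complex linear function on $\BC^d$, and let $(\varphi_n)$ be a bounded sequence in $\CH_\lambda$. Then
$$2\Re\int\big(p\,\ol\ell+(p-1)\,\ell\big)\,\frac{\varphi_n}{f_n}\,d\mu_n\ \leq\
\|\varphi_n\|_\lambda^2+\int Q(\ell)\,d\mu_n+o(1).$$
\end{lem}

\begin{proof}

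Replace $\varphi_n$ by $\varphi_n-\langle\varphi_n,f_n\rangle_\lambda\, f_n$. This does not increase the right-hand side.
It does not change the left-hand side, because $\int \ell\,d\mu_n=\int\ol\ell\,d\mu_n=0$. So we may assume that
$\varphi_n$ is orthogonal to $f_n$.

\medskip

Expanding $Q(u-\ell)\geq 0$ gives
$$2\Re\big((p\,\ol\ell+(p-1)\,\ell)\,u\big)\leq Q(u)+Q(\ell).$$
Put $u=\varphi_n/f_n$, integrate against $\mu_n$, and apply Lemma~\ref{l:variation}(b).

\end{proof}

\ssec{Proof of Proposition~\ref{p:key}}

\sssec{}

Set $\tau=(p-1)/(\lambda+1)$. For $1\leq j\leq d$ and $\omega\in\{1,i\}$, apply Lemma~\ref{l:linear} to
$$\ell=\omega z_j,\qquad \varphi_n=p\,\omega\,A_jf_n+\tau\,\ol\omega\,B_jf_n.$$
We average over the two values of $\omega$. This cancels all terms that contain $\omega^2$ or $\ol\omega^2$; in
particular, the average of $Q(\omega z_j)$ is $p|z_j|^2$. We then sum over $j$, using \eqref{e:radius} and the fact that
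$\mu_n$ has mass at most $1$. The result is
\begin{multline} \label{e:summed}
2\Re\int\frac{p^2\sum_j\ol z_j\,A_jf_n+(p-1)\,\tau\sum_j z_j\,B_jf_n}{f_n}\,d\mu_n\\
\leq\ p^2\sum_j\|A_jf_n\|_\lambda^2+\tau^2\sum_j\|B_jf_n\|_\lambda^2+pr+o(1).
\end{multline}

\sssec{}

Write $\kappa_n=\langle\kappa f_n,f_n\rangle_\lambda$ and $\rho_n=\|f_n-f_n(0)\|_\lambda^2$. By
Proposition~\ref{p:operators}, the numerator on the left of \eqref{e:summed} is the boundary value of
$$p^2\,\kappa f_n+(p-1)\,\tau\,\big(f_n-f_n(0)\big),$$
which is a bounded sequence in $\CH_\lambda$. By Lemma~\ref{l:variation}(a), the left-hand side therefore equals
$$2p^2\kappa_n+2(p-1)\,\tau\rho_n+o(1).$$
Again by Proposition~\ref{p:operators}, the right-hand side is at most
$$p^2\kappa_n+(\lambda+1)\,\tau^2\rho_n+pr+o(1).$$
With our choice of $\tau$, we arrive at
$$\frac{(p-1)^2}{\lambda+1}\,\rho_n\ \leq\ p^2\Big(\frac rp-\kappa_n\Big)+o(1).$$
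Since $f_n$ is a unit vector, Lemma~\ref{l:kappa} gives $\kappa_n\geq r/p$. Hence $\rho_n\to 0$.

\medskip

This proves Proposition~\ref{p:key}, and with it Theorem~\ref{t:main}. \qed

\section{Fourier extension from cones of matrices}

\ssec{The sharp inequality}

\sssec{}

Let $\BF$ be $\BR$ or $\BC$, and let $\theta$ be $1/2$ or $1$, respectively. Fix integers $1\leq k<n$, and set
$$\lambda=k\theta,\qquad \nu=1+(n-1)\theta,\qquad q=\frac{2\nu}{\lambda}.$$
Let $V$ be the real vector space of self-adjoint $n\times n$ matrices over $\BF$, with a Lebesgue measure $dx$. Put
$$I=\int_V\det(1+x^2)^{-\nu}\,dx.$$
We give $\BF^{n\times k}$ its standard Lebesgue measure. For $F\in (L^1\cap L^2)(\BF^{n\times k})$ and $x\in V$, set
$$\CE F(x)=\int F(y)\,e^{i\tr(xyy^*)}\,dy.$$

\begin{thm} \label{t:extension}
The operator $\CE$ extends to $L^2(\BF^{n\times k})$, and
$$\|\CE F\|_{L^q(V)}\leq (2\pi)^{n\lambda/2}\,I^{1/q}\,\|F\|_{L^2}.$$
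Equality holds if and only if $F(y)=c\,e^{-\tr(Ayy^*)}$, where $c\in \BC$ and $A=A_1+iA_2$, with $A_1,A_2\in V$ and $A_1$
positive definite.
\end{thm}

\ssec{Proof of Theorem~\ref{t:extension}}

\sssec{}

Let $D$ be the unit ball of $V+iV$ for the operator norm. It is a tube domain of rank $n$ with $a=2\theta\leq 2$.
Its generic norm is $\det(1-zw^*)$, and $S$ consists of the unitary matrices in $V+iV$. The number $\lambda$ is a Wallach
point with $0<\lambda<\nu$, so Theorem~\ref{t:main} applies.

\medskip

The Cayley transform $\mathsf c(z)=i(1+z)(1-z)^{-1}$ maps $D$ onto the tube of elements of $V+iV$ with positive definite
imaginary part. A direct computation gives
\begin{equation} \label{e:Cayley}
\frac{\mathsf c(z)-\mathsf c(w)^*}{2i}=(1-z)^{-1}(1-zw^*)(1-w^*)^{-1}.
\end{equation}
The set $S'=\{z\in S:\det(1-z)\neq 0\}$ has full measure. The map $\mathsf c$ identifies it with $V$, and carries
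$\sigma$ to $I^{-1}\det(1+x^2)^{-\nu}\,dx$; see \cite[Ch.~X]{FK2}.

\sssec{}

For $w\in D$, consider the Gaussian
$$E_w(y)=(2/\pi)^{n\lambda/2}\ \ol{\det(1-w)^{-\lambda}}\ \exp\big(-i\tr(\mathsf c(w)^*yy^*)\big).$$
The multiples of the $E_w$ are exactly the functions listed in the theorem. For $A$ as in the theorem, we have
$\int e^{-\tr(Ayy^*)}\,dy=\pi^{n\lambda}\det(A)^{-\lambda}$. Together with \eqref{e:Cayley}, this gives
$$\langle E_w,E_z\rangle_{L^2}=h(z,w)^{-\lambda}.$$
Hence the formula $(JF)(z)=\langle F,E_z\rangle_{L^2}$ defines a partial isometry $J$ from $L^2(\BF^{n\times k})$ onto
$\CH_\lambda$. Its initial space is the closed span of the $E_w$, and $JE_w=h(\cdot,w)^{-\lambda}$.

\sssec{}

Let $F\in L^1\cap L^2$. By dominated convergence, at each $z\in S'$ the function $JF$ has the radial limit
$$(2/\pi)^{n\lambda/2}\,\det(1-z)^{-\lambda}\ \CE F(\mathsf c(z)).$$
By \secref{sss:boundary}, this is its boundary value in $L^q(S)$. For $x=\mathsf c(z)$ we have $1-z=2i(x+i)^{-1}$, and so
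$$|\det(1-z)|^{-q\lambda}=4^{-n\nu}\det(1+x^2)^{\nu}.$$
Changing variables, we obtain
$$\|\CE F\|_{L^q(V)}=(2\pi)^{n\lambda/2}\,I^{1/q}\,\|JF\|_{L^q(S)}.$$

By Theorem~\ref{t:main}(a), we have $\|JF\|_{L^q(S)}\leq \|JF\|_\lambda\leq \|F\|_{L^2}$. This proves the inequality, and the
last identity extends to all $F\in L^2$ by continuity. By Theorem~\ref{t:main}(b), equality holds exactly when $F$ lies in
the initial space of $J$ and $JF\in \CM$. This means that $F$ is a multiple of some $E_w$. \qed

\end{document}
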